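\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\hk}{\mathcal{H}_k}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Hecke eigenvalues at small primes]{Hecke eigenvalues at small primes, beyond the generalized Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Hecke eigenform $f$ of weight $k$ and level one, the generalized Riemann hypothesis gives cancellation in $\sum_{p\le y}\lambda_f(p)$ once $y$ exceeds about $(\log k)^2$. We prove unconditionally that, for almost all $k$, this sum has a power saving for \emph{every} $f$ of weight $k$ already at $y=(\log k)^{2-\delta}$, where $\delta>0$ is absolute. Hence every such $f$ has a negative eigenvalue at $p$ or $p^2$ for some prime $p\le(\log k)^{2-\delta}$. The main new ingredient is a sum-product estimate for the off-diagonal terms of the Petersson formula. We also show that, for almost all $k$, every $f$ of weight $k$ has $\lambda_f(p)<0$ for some prime $p\le(\log k)^{3+\ep}$.
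\end{abstract}

\maketitle

\section{Introduction}

For an even integer $k$, we write $\hk$ for the basis of Hecke eigenforms of the space of cusp forms of weight $k$ for $\textup{SL}(2,\mathbb{Z})$, so that $|\hk|=k/12+O(1)$. We normalize $f\in\hk$ by
$$
f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-1)/2}e(nz),\qquad \lambda_f(1)=1,
$$
with $e(z)=e^{2\pi iz}$. The function $\lambda_f$ is then real and multiplicative. At a prime $p$, Deligne's bound and the Hecke relations give
\begin{equation}\label{Eq:Hecke}
\lambda_f(p)=2\cos\theta_f(p)\in[-2,2],\qquad \lambda_f(p^2)=\lambda_f(p)^2-1.
\end{equation}

Kowalski, Lau, Soundararajan and Wu \cite{KLSW} investigated how long the sequence $\lambda_f(n)$ can stay non-negative, a question modelled on that of the least quadratic non-residue. Since $\lambda_f$ is not completely multiplicative, the least non-residue has several analogues:
\begin{itemize}
\item $n_f$, the least integer $n$ with $\lambda_f(n)<0$;
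\item $p_f$, the least prime $p$ with $\lambda_f(p)<0$;
\item $q_f$, the least prime $p$ with $\lambda_f(p)<0$ or $\lambda_f(p^2)<0$.
\end{itemize}
By \eqref{Eq:Hecke}, $q_f$ is also the least prime with $\lambda_f(p)<1$, and $n_f\le\min(p_f,q_f^2)$. The Sato--Tate model predicts that the maximum over $\hk$ of each of these quantities is $(\log k)^{1+o(1)}$. The lower bound in this prediction was recently proved by Lamzouri \cite{La26}, who constructed forms for which all three are $\gg\log k/\log\log k$. Ng and Wang \cite{NgWa} extended his result to symmetric powers of Maass forms.

Much less is known about the upper bound. The unconditional estimates valid for all forms are powers of $k$ (see \cite{KLSW, Ma12}). The generalized Riemann hypothesis (GRH) yields
\begin{equation}\label{Eq:GRH}
\sum_{p\le y}\lambda_f(p)\ll \sqrt y\,\log(ky),
\end{equation}
and leads to the bound $O((\log k)^2)$. Estimate \eqref{Eq:GRH} is trivial for $y\le(\log k)^2$.

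Averaging in the manner of Linnik stops at the same place. Lau and Wu \cite{LaWu08} showed that $n_f\ll\log k$ for most $f\in\hk$ (see also Duke and Kowalski \cite{DuKo}), but their bound for the number of exceptions is $k^{1-o(1)}$. To control the \emph{maximum} over $\hk$ for almost all $k\le K$, one wants $o(K)$ exceptions among the $\asymp K^2$ forms of weight at most $K$. The large sieve of Deshouillers and Iwaniec \cite{DeIw}, applied to a power of the sum over primes, bounds the number of these forms with $q_f>(\log K)^A$ by $K^{2/A+o(1)}$. This again requires $A>2$.

Our main result passes the exponent $2$.

\begin{thm}\label{Thm:Main}
There is an absolute constant $0<\delta<1/2$ with the following property. Let $(\beta_p)$ be any sequence in $[-1,1]$ indexed by the primes. Then all but $O(K^{1-\delta})$ of the forms $f\in\hk$ with $k\le K$ satisfy
$$
\bigg|\sum_{p\le y}\beta_p\lambda_f(p)\bigg|\le y^{1-\delta}\qquad\text{for all}\quad(\log k)^{2-\delta}\le y\le\exp\big(\sqrt{\log k}\big).
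$$
The implied constant is absolute. In particular, for all but $O(K^{1-\delta})$ even $k\le K$, this bound holds for every $f\in\hk$.
\end{thm}

\begin{cor}\label{Cor:Signs}
For all but $O(K^{1-\delta})$ even $k\le K$, every $f\in\hk$ has $\lambda_f(p)<(\log k)^{-\delta}$ for some prime $p\le(\log k)^{2-\delta}$. For these $k$ we have
$$
\frac{\log k}{\log\log k}\ll\max_{f\in\hk}q_f\le(\log k)^{2-\delta}.
$$
\end{cor}

The lower bound here is Lamzouri's. The exponent $2$ in the range of \eqref{Eq:GRH} is also the source of Littlewood's constant $2$ in the conditional bounds for $L$-functions at $s=1$. For $L(s,f)=\sum_n\lambda_f(n)n^{-s}$, the inequalities in the next statement were known under GRH with $2$ in place of $2-\delta$, and they are expected to hold with $1$ (see \cite{CoMi, LaWu06}).

\begin{cor}\label{Cor:Littlewood}
For all but $O(K^{1-\delta})$ even $k\le K$, every $f\in\hk$ satisfies
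$$
\Big(\big(2-\delta+o(1)\big)\frac{6e^{\gamma}}{\pi^2}\log\log k\Big)^{-2}\le L(1,f)\le\Big(\big(2-\delta+o(1)\big)e^{\gamma}\log\log k\Big)^{2},
$$
where $o(1)\to0$ as $k\to\infty$.
\end{cor}

We do not obtain an exponent below $2$ for $n_f$ or $p_f$. Theorem \ref{Thm:Main} does isolate the remaining obstruction. If $f$ is not exceptional and $p_f>y=(\log k)^{2-\delta}$, then $0\le\lambda_f(p)\le y^{-\delta/2}$ for all but $y^{1-\delta/2}$ primes $p\le y$. Such a form looks dihedral at small primes. A separate argument excludes this behaviour for somewhat larger $y$.

\begin{thm}\label{Thm:Main2}
For every $\ep>0$ there is $\eta>0$ such that, for all but $O_\ep(K^{1-\eta})$ even $k\le K$,
$$
\max_{f\in\hk}n_f\le\max_{f\in\hk}p_f\le(\log k)^{3+\ep}.
$$
\end{thm}

We now describe the proof of Theorem \ref{Thm:Main}. We detect the exceptional forms with a non-negative polynomial in the $\lambda_f(p)$, and apply the Petersson formula averaged over $k$, following Iwaniec, Luo and Sarnak \cite{ILS00}. When $y<(\log K)^2$, the polynomial has to involve $\lambda_f(n)$ with $n$ slightly larger than $K^4$. Off-diagonal terms with the phase $e(2\sqrt n/c)$ then appear, and estimating them trivially gives slightly more than $K$ exceptions. Thus any power saving in these terms is enough.

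The difficulty is that the relevant integers $n\le N$ form a set of size less than $\sqrt N$. Bilinear estimates give nothing here, and the example of the squares shows that a set of this size, even one with multiplicative structure, need not produce any cancellation. Our integers, however, are squarefree. We factor $n$ into $36$ pieces and apply the Cauchy--Schwarz inequality in each of them. Because square roots of squarefree integers are linearly independent, this doubles the dimension of each variable. We can then use the Fourier decay of multiplicative convolutions, which Bourgain \cite{Bo10} derived from the discretized sum-product theorem, in the sharp form due to Orponen, de Saxc\'e and Shmerkin \cite{OdSS}. Sum-product estimates were used to pass a similar square-root barrier, for explicit restricted isometries, in \cite{BDFKK}. We have not computed $\delta$.

For Theorem \ref{Thm:Main2} we expand the Kloosterman sums at squares in Dirichlet characters, as in the work of Khan and Young \cite{KhYo} and of Young \cite{Yo}. The real characters would contribute about $K$ exceptions, but their main terms vanish. As in Venkatesh's work \cite{Ve}, this reflects the absence of dihedral forms of level one.

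\section{Preliminary results}

Throughout, $K$ is large and $\F(K)$ is the union of the sets $\hk$ with $K<k\le2K$. Exponents $o(1)$ tend to $0$ as $K\to\infty$, uniformly in all parameters that have not been fixed. We write $d(n)$ for the divisor function and $S(m,n;c)$ for the Kloosterman sum.

\subsection{The Petersson formula averaged over the weight}
The harmonic weight of $f\in\hk$ is
\begin{equation}\label{Eq:Harmonic}
\omega_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle}=\frac{2\pi^2}{(k-1)L(1,\operatorname{sym}^2f)}\gg\frac1{k(\log k)^3}.
\end{equation}
Fix an even smooth function $h\ge0$, supported in $1/2\le|u|\le3$ and equal to $1$ on $[3/4,2]$. Put
$$
\Delta(n)=\sum_{\substack{k\ge2\\ k\text{ even}}}h\Big(\frac{k-1}K\Big)\sum_{f\in\hk}\omega_f\lambda_f(n).
$$
The next lemma is essentially contained in \cite[Section 8]{ILS00}.

\begin{lem}\label{Lem:Petersson}
We have $\Delta(1)\ll K$, and for $n\ge2$,
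\begin{equation}\label{Eq:Petersson}
\Delta(n)=-\pi\im\sum_{c\ge1}\frac{S(n,1;c)}c\,e\Big(\frac{2\sqrt n}c\Big)V\Big(\frac{4\pi\sqrt n}{cK^2}\Big)+O\Big(\frac{\sqrt n}{K^4}\Big).
\end{equation}
Here $V$ depends only on $h$, and $V(v)\ll_B\min(1,v^B)$ for every $B>0$. The transform $\widetilde V(s)=\int_0^\infty V(v)v^{-s-1}dv$ is holomorphic for $\re s>-1/2$ and decays rapidly in vertical strips, and $\widetilde V(0)$ is real.
\end{lem}

\begin{proof}
The Petersson formula states that
$$
\sum_{f\in\hk}\omega_f\lambda_f(n)=\mathbf 1_{n=1}+2\pi i^{k}\sum_{c\ge1}\frac{S(n,1;c)}cJ_{k-1}\Big(\frac{4\pi\sqrt n}c\Big).
$$
We use the expansion $\sin(x\cos\phi)=-2\sum_ki^kJ_{k-1}(x)\cos((k-1)\phi)$, where $k$ runs over the positive even integers. With $\widehat h(t)=\int h(u)e(-ut)du$, it gives
\begin{align*}
-2\sum_ki^kh\Big(\frac{k-1}K\Big)J_{k-1}(x)&=\int_{\mathbb R}\widehat h(t)\sin\Big(x\cos\frac{2\pi t}K\Big)dt\\
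&=\im\Big(e^{ix}V\Big(\frac x{K^2}\Big)\Big)+O\Big(\frac x{K^4}\Big),
\end{align*}
where $V(v)=\int\widehat h(t)e^{-2\pi^2ivt^2}dt$. In the last step we replaced the cosine by its Taylor polynomial of degree $2$. Summing the error term over $c$ with Weil's bound $|S(n,1;c)|\le d(c)\sqrt c$, we obtain \eqref{Eq:Petersson}. For $n=1$ there is an additional diagonal term of size $O(K)$.

Evaluating the Gaussian integral shows that $V(v)=v^{-1/2}\Phi(1/v)$, where
$$
\Phi(z)=\frac{e^{-i\pi/4}}{\sqrt{2\pi}}\int_{\mathbb R}h(u)e^{iu^2z/2}du.
$$
Since $h$ vanishes near $0$, $\Phi$ is a Schwartz function. This gives the bound for $V$, and hence $\Delta(1)\ll K$. It also gives the analytic properties of $\widetilde V(s)=\int_0^\infty\Phi(z)z^{s-1/2}dz$. Finally, we have $\int_0^\infty z^{-1/2}e^{iu^2z/2}dz=\sqrt{2\pi}e^{i\pi/4}/|u|$, with uniform convergence on the support of $h$. Therefore $\widetilde V(0)=\int h(u)|u|^{-1}du$, which is real.
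\end{proof}

Inserting Weil's bound in \eqref{Eq:Petersson} gives
\begin{equation}\label{Eq:Trivial}
\Delta(n)\ll n^{1/4}K^{-1}\log K\qquad(2\le n\le K^6).
\end{equation}

\subsection{A polynomial majorant}\label{Sec:Blocks}
Fix $A\ge3/2$ and put $\alpha=1-1/A\ge1/3$. Let $y$ and $N$ satisfy
\begin{equation}\label{Eq:Range}
(\log K)^A\le y\le\exp\big(2\sqrt{\log K}\big),\qquad K\le N\le K^5.
\end{equation}
Let $\cP$ be the set of primes in $(y/2,y]$, let $r$ be the largest integer with $y^{2r}\le N$, and put $J=\lfloor|\cP|/r\rfloor$. Then $y=K^{o(1)}$ and $r=o(\log K)$, so that $C^r=K^{o(1)}$ for every constant $C>0$. By the prime number theorem,
\begin{equation}\label{Eq:J}
J\ge\frac y{6\log K}\ge\frac{y^\alpha}6.
\end{equation}

A \emph{system of blocks} is a sequence $\cP_1,\dots,\cP_r$ of disjoint subsets of $\cP$, each of size $J$. Given such a system, let $\bn_1,\dots,\bn_r$ be independent random variables, with $\bn_i$ uniformly distributed on the products of two distinct primes of $\cP_i$. For $I\subseteq\{1,\dots,r\}$ put
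$$
\bn_I=\prod_{i\in I}\bn_i,\qquad N_I=y^{2|I|}.
$$
The integer $\bn_I$ is squarefree, and it satisfies $N_IK^{-o(1)}\le\bn_I\le N_I$ and
\begin{equation}\label{Eq:Atoms}
\max_m\PP(\bn_I=m)=\binom J2^{-|I|}\le N_I^{-\alpha}K^{o(1)}.
\end{equation}

\begin{lem}\label{Lem:Majorant}
Let $\nu\in\{1,2\}$, $y^{-1/10}\le\vartheta\le1$ and $\beta_p\in[-1,1]$, and put $\beta(n)=\prod_{p\mid n}\beta_p$. Let $M$ be the number of $f\in\F(K)$ such that
\begin{equation}\label{Eq:Biased}
\bigg|\sum_{p\in\cP}\beta_p\lambda_f(p^\nu)\bigg|\ge\vartheta|\cP|.
\end{equation}
Then there is a system of blocks for which
$$
M\le K^{1+o(1)}\vartheta^{-2r}\bigg(KN^{-\alpha/2}+\max_{I\ne\emptyset}\Big(\frac{N_I}N\Big)^{\alpha/2}\big|\E\,\beta(\bn_I)\Delta(\bn_I^\nu)\big|\bigg).
$$
\end{lem}

\begin{proof}
Choose a system of blocks uniformly at random, and put
$$
P_i(f)=\frac1J\sum_{p\in\cP_i}\beta_p\lambda_f(p^\nu).
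$$
The summands lie in $[-3,3]$. Suppose that $f$ satisfies \eqref{Eq:Biased}. By Hoeffding's inequality for sampling without replacement \cite{Ho}, the probability that $|P_i(f)|<\vartheta/2$ for some $i$ is at most $2r\exp(-J\vartheta^2/72)$. This is less than $1/2$, since $r\le y$ and $J\vartheta^2\ge y^{2/15}/6$. We may therefore fix a system for which at least $M/2$ forms $f\in\F(K)$ satisfy $|P_i(f)|\ge\vartheta/2$ for all $i$.

Separating the diagonal terms in the square shows that, for every eigenform $f$,
$$
0\le P_i(f)^2\le P_i^+(f):=\frac9J+\Big(1-\frac1J\Big)\E\,\beta(\bn_i)\lambda_f(\bn_i^\nu).
$$
We sum $h((k-1)/K)\,\omega_f\prod_iP_i^+(f)$ over all $k$ and $f\in\hk$. Using \eqref{Eq:Harmonic}, the multiplicativity of $\lambda_f$ and the disjointness of the blocks, we get
$$
\frac{M(\vartheta/2)^{2r}}{K(\log K)^3}\ll\sum_{I\subseteq\{1,\dots,r\}}\Big(\frac9J\Big)^{r-|I|}\big|\E\,\beta(\bn_I)\Delta(\bn_I^\nu)\big|.
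$$
There are $2^r=K^{o(1)}$ sets $I$, and $(9/J)^{r-|I|}\le(N_I/N)^{\alpha/2}K^{o(1)}$ by \eqref{Eq:J}. The lemma follows on using $\Delta(1)\ll K$ for the empty set.
\end{proof}

\subsection{An exponential sum over products of small primes}
We need the following case of \cite[Theorem 1.5]{OdSS}.

\begin{lem}[Orponen, de Saxc\'e and Shmerkin]\label{Lem:Decay}
Let $m\ge2$ be an integer and let $1/m<s<1$. There is $\eta_0>0$ such that the following holds for all sufficiently large $\xi$. Let $\mu_1,\dots,\mu_m$ be probability measures on $[-1,1]$ such that $\mu_j(E)\le\xi^{\eta_0}\rho^s$ for every interval $E$ of length $\rho\in[1/\xi,1]$. Then
$$
\bigg|\int e(\xi x_1\cdots x_m)\,d\mu_1(x_1)\cdots d\mu_m(x_m)\bigg|\le\xi^{-\eta_0}.
$$
\end{lem}

In \cite{OdSS} the hypothesis is that the $s$-energy of each $\mu_j$, smoothed at scale $1/\xi$, is at most a small fixed power of $\xi$. Under our hypothesis a dyadic decomposition bounds this energy by $O(\xi^{\eta_0}\log\xi)$, which suffices if $\eta_0$ is small.

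The next proposition is the key step in the proof of Theorem \ref{Thm:Main}.

\begin{prop}\label{Prop:Key}
There is an absolute constant $0<\eta_1<1$ such that the following holds for large $K$ in the setting of Section \ref{Sec:Blocks}. Take any system of blocks, any $I$ with $N_I\ge K^3$, any integer $1\le c\le K^{1/2}$ and any multiplicative function $b$ with $|b|\le1$. Then
$$
\bigg|\E\,b(\bn_I)S(\bn_I,1;c)\,e\Big(\frac{2\sqrt{\bn_I}}c\Big)\bigg|\le c^{37}K^{-\eta_1}.
$$
\end{prop}

\begin{proof}
We use \eqref{Eq:Atoms} only with $1/3$ in place of $\alpha$, so nothing below depends on $A$. Partition $I$ into sets $I_1,\dots,I_{36}$ whose sizes differ by at most $1$, and put
$$
U=N_I^{1/36},\qquad u_j=\bn_{I_j},\qquad x_j=\sqrt{u_j/N_{I_j}},\qquad\xi=\frac{2\sqrt{N_I}}c.
$$
Then $U\ge K^{1/12}$, $N_{I_j}=UK^{o(1)}$, $K^{-o(1)}\le x_j\le1$ and $K\le\xi\le2U^{18}$.

The Kloosterman sum is at most $c$ in absolute value, and it is determined by the residues of $u_1,\dots,u_{36}$ modulo $c$. We split according to these $c^{36}$ classes. It then suffices to prove that
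$$
\Sigma:=\E\,B_1(u_1)\cdots B_{36}(u_{36})\,e(\xi x_1\cdots x_{36})
$$
satisfies $|\Sigma|\le K^{-\eta_1}$ for all functions $B_j$ bounded by $1$.

Let $(u_j',x_j')$ be independent copies of $(u_j,x_j)$. We apply the Cauchy--Schwarz inequality $36$ times, with $u_j$ as the inner variable at the $j$-th step. The first two steps remove all the functions $B_j$, and we arrive at
$$
|\Sigma|^{2^{36}}\le\E\,e\bigg(\xi\prod_{j=1}^{36}(x_j-x_j')\bigg).
$$
By \eqref{Eq:Atoms} we have $\PP(u_j=u_j')\le U^{-1/3}K^{o(1)}\le K^{-1/40}$. Let $\mu_j$ be the law of $x_j-x_j'$ conditioned on $u_j\ne u_j'$. Then
\begin{equation}\label{Eq:AfterCS}
|\Sigma|^{2^{36}}\le\bigg|\int e(\xi t_1\cdots t_{36})\,d\mu_1(t_1)\cdots d\mu_{36}(t_{36})\bigg|+36K^{-1/40}.
\end{equation}
We claim that every interval $E$ of length $\rho\in[1/\xi,1]$ satisfies
\begin{equation}\label{Eq:Frostman}
\mu_j(E)\le\rho^{1/27}K^{o(1)}.
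\end{equation}
Since $36/27>1$ and $\xi\ge K$, the proposition follows from \eqref{Eq:AfterCS}, \eqref{Eq:Frostman} and Lemma \ref{Lem:Decay}.

Suppose first that $U^{-9}<\rho\le1$. Fix $x_j'$. Since $x_j\ge K^{-o(1)}$, the condition $x_j-x_j'\in E$ confines $\log u_j$ to a union of $K^{o(1)}$ intervals of length $\rho$. Let $I'\subseteq I_j$ be as large as possible subject to $N_{I'}\le1/\rho$, so that $N_{I'}\ge\min(1/\rho,U)K^{-o(1)}$. The logarithms of distinct positive integers up to $1/\rho$ differ by more than $\rho$. Hence, once $\bn_{I_j\setminus I'}$ is fixed, each of our intervals allows at most one value of $\bn_{I'}$. By \eqref{Eq:Atoms} we deduce that
$$
\mu_j(E)\le\max(\rho,1/U)^{1/3}K^{o(1)}\le\rho^{1/27}K^{o(1)}.
$$

Now suppose that $1/\xi\le\rho\le U^{-9}$. Let $(u,u')\ne(v,v')$ be two possible values of $(u_j,u_j')$ with $u\ne u'$ and $v\ne v'$, and put
$$
z=\sqrt u-\sqrt{u'}-\sqrt v+\sqrt{v'}.
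$$
The square roots of distinct squarefree integers are linearly independent over $\mathbb Q$. Thus $z=0$ would force the multisets $\{u,v'\}$ and $\{u',v\}$ to coincide, which we have excluded. So $z$ is a non-zero algebraic integer of degree at most $16$, whose conjugates are at most $4N_{I_j}^{1/2}$ in absolute value. Taking the norm gives
$$
|z|N_{I_j}^{-1/2}\ge4^{-15}N_{I_j}^{-8}>U^{-9}.
$$
It follows that at most one pair $(u_j,u_j')$ with $u_j\ne u_j'$ has $x_j-x_j'\in E$. Applying \eqref{Eq:Atoms} to both coordinates and using $\xi\le2U^{18}$, we obtain
$$
\mu_j(E)\le U^{-2/3}K^{o(1)}\le\xi^{-1/27}K^{o(1)}\le\rho^{1/27}K^{o(1)}.
$$
This proves \eqref{Eq:Frostman}.
\end{proof}

\subsection{Kloosterman sums at squares}
This subsection is needed only for Theorem \ref{Thm:Main2}. Put $F(w;c)=S(w^2,1;c)e(2w/c)$. For coprime $c_1$ and $c_2$, the Chinese remainder theorem gives
\begin{equation}\label{Eq:Twisted}
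F(w;c_1c_2)=F(w\overline{c_2};c_1)F(w\overline{c_1};c_2).
\end{equation}
If $(w,c)=1$, then $S(w^2,1;c)=S(w,w;c)$, and so
\begin{equation}\label{Eq:Expansion}
F(w;c)=\sum_{\substack{x\bmod c\\(x,c)=1}}e\Big(\frac{w(x+1)^2\overline x}c\Big)=\sum_{q\mid c}\ \sideset{}{^*}\sum_{\chi\bmod q}G(\chi;c)\chi(w).
\end{equation}
Here the star restricts the sum to primitive characters, and $G(\chi;c)$ is the mean of $F(w;c)\overline\chi(w)$ over the reduced residues $w$ modulo $c$. In particular $|G(\chi;c)|\le c$. We write $g(c)$ for the value at the trivial character. These coefficients were studied in \cite{KhYo, Yo}, and we prove the facts that we need.

\begin{lem}\label{Lem:Local}
The function $g$ is multiplicative, with $g(p)=1/(p-1)$, and $g(p^{2l})=p^l$, $g(p^{2l+1})=0$ for $l\ge1$. Let $\chi$ be primitive modulo $q$, and let $c_1$ run over the integers with $q\mid c_1\mid q^\infty$. Then $G(\chi;c_1c_2)=G(\chi;c_1)\overline\chi(c_2)g(c_2)$ for $(c_2,q)=1$, and
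\begin{equation}\label{Eq:LocalBounds}
\sum_{c_1}\frac{|G(\chi;c_1)|}{c_1}\le\frac{d(q)^2}q,\qquad\sum_{c_1}\frac{|G(\chi;c_1)|}{c_1^{3/4}}\le d(q)^2.
\end{equation}
If $\chi$ is real and $q>1$, then
\begin{equation}\label{Eq:Vanishing}
\sum_{c_1}\frac{G(\chi;c_1)}{c_1}=0.
\end{equation}
\end{lem}

\begin{proof}
Let $\chi_p$ be the component of $\chi$ at $p$. By \eqref{Eq:Twisted},
\begin{equation}\label{Eq:FactorG}
G(\chi;c)=\prod_{p^j\Vert c}G(\chi_p;p^j)\,\overline{\chi_p}(c/p^j),
\end{equation}
which gives both multiplicativity statements. Evaluating the Ramanujan sum over $w$ in \eqref{Eq:Expansion}, we find that
$$
g(p^j)=\#\{x:p^j\mid(x+1)^2\}-\frac1{p-1}\#\{x:p^{j-1}\Vert(x+1)^2\},
$$
where $x$ runs over the units modulo $p^j$. The stated values of $g$ follow.

Now let $\psi$ be primitive modulo $p^i$ with $i\ge1$, and let $\tau(\psi)$ be its Gauss sum. For $j\ge i$, consider the mean of $\overline\psi(w)e(wz/p^j)$ over the units $w$ modulo $p^j$. It equals $\psi(z')\tau(\overline\psi)/\varphi(p^i)$ if $z=p^{j-i}z'$ with $p\nmid z'$, and it vanishes otherwise. Hence $G(\psi;p^j)=0$ unless $j=i+2l$ with $l\ge0$. In that case we write $x=p^lu-1$ and get
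$$
G(\psi;p^{i+2l})=\frac{\tau(\overline\psi)p^l}{\varphi(p^i)}\sum_{u\bmod p^i}\psi(u)^2\,\overline\psi(p^lu-1).
$$
Inserting $\overline\psi(z)=\tau(\psi)^{-1}\sum_a\psi(a)e(az/p^i)$ shows that the sum over $u$ equals $T_l\,\overline{\tau(\psi)}/\tau(\psi)$, where $T_l=\sum_{u\bmod p^i}\psi(u)^2e(p^lu/p^i)$. Thus
\begin{equation}\label{Eq:LocalG}
G(\psi;p^{i+2l})=\epsilon_\psi\frac{p^{i/2+l}}{\varphi(p^i)}T_l,
\end{equation}
where $|\epsilon_\psi|=1$ and $\epsilon_\psi$ does not depend on $l$.

If $\psi^2$ has conductor $p^{i'}>1$, then $T_l=0$ unless $l=i-i'$, in which case $|T_l|=p^{l+i'/2}$. If $\psi$ is real, then $T_l$ equals $0$, $-p^{i-1}$ or $\varphi(p^i)$ according as $l<i-1$, $l=i-1$ or $l\ge i$. In both cases $\sum_l|T_l|p^{-l}\le2p^{i/2}$ and $|T_l|\le\varphi(p^i)$. By \eqref{Eq:LocalG}, the local factors at $p$ of the two sums in \eqref{Eq:LocalBounds} are therefore at most $4p^{-i}$ and $4$ respectively. This proves \eqref{Eq:LocalBounds}.

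Finally, let $\chi$ be real. Only those $c_1$ for which $c_1/q$ is a square contribute to \eqref{Eq:Vanishing}, and for these the factors $\overline{\chi_p}(c_1/p^j)$ in \eqref{Eq:FactorG} do not depend on $c_1$. The sum thus factors over the primes $p\mid q$, and each factor is a multiple of $\sum_lT_lp^{-l}=-1+1=0$.
\end{proof}

\section{Proof of Theorem \ref{Thm:Main} and its corollaries}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By a dyadic decomposition, it is enough to bound the number of exceptions in $\F(K)$ for large $K$. With $\eta_1$ as in Proposition \ref{Prop:Key}, we choose
$$
\kappa=\frac{\eta_1}{200},\qquad\alpha=\frac{1+\kappa/2}{2+2\kappa},\qquad A=\frac1{1-\alpha},\qquad N=K^{4+4\kappa}.
$$
Note that $3/2<A<2$. Let $y$ satisfy \eqref{Eq:Range}, and apply Lemma \ref{Lem:Majorant} with $\nu=1$ and $\vartheta=y^{-\kappa/20}$. We have
\begin{equation}\label{Eq:Diagonal}
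KN^{-\alpha/2}=K^{-\kappa/2},\qquad\vartheta^{-2r}\le N^{\kappa/20}\le K^{\kappa/4}.
\end{equation}

Let $I\ne\emptyset$. If $N_I<K^3$, then $\Delta(\bn_I)\ll K^{-1/4}\log K$ by \eqref{Eq:Trivial}. If $N_I\ge K^3$, we use \eqref{Eq:Petersson}. Since $\sqrt{\bn_I}\le K^{2+2\kappa}$, the error term and the terms with $c>K^{3\kappa}$ contribute $O(1/K)$. In the other terms we write
\begin{equation}\label{Eq:Mellin}
V(v)=\frac1{2\pi}\int_{\mathbb R}\widetilde V(it)v^{it}dt
\end{equation}
and apply Proposition \ref{Prop:Key} with $b(n)=\beta(n)n^{it/2}$. This gives
$$
\E\,\beta(\bn_I)\Delta(\bn_I)\ll K^{-\eta_1}\sum_{c\le K^{3\kappa}}c^{36}+\frac1K\ll K^{111\kappa-\eta_1}\ll K^{-\kappa}.
$$
Combining these bounds with \eqref{Eq:Diagonal}, we conclude that
\begin{equation}\label{Eq:Dyadic}
\bigg|\sum_{y/2<p\le y}\beta_p\lambda_f(p)\bigg|\le y^{1-\kappa/20}
\end{equation}
for all but $K^{1-\kappa/4+o(1)}$ forms $f\in\F(K)$.

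The range \eqref{Eq:Range} contains $K^{o(1)}$ integers $y$. So, outside a set of $O(K^{1-\kappa/5})$ forms, \eqref{Eq:Dyadic} holds for all of these integers at once. For the remaining forms we split the sum over $p\le y$ dyadically, and bound the contribution of the primes up to $(\log K)^A$ trivially. This yields
$$
\sum_{p\le y}\beta_p\lambda_f(p)\ll y^{1-\kappa/20}+(\log K)^A\qquad\text{for }\ 1\le y\le\exp\big(2\sqrt{\log K}\big).
$$
Since $A<2$, we can fix $0<\delta<\kappa/20$ with $(2-\delta)(1-\delta)>A$. The right-hand side is then $o(y^{1-\delta})$ for $y\ge(\log k)^{2-\delta}$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Signs}]
Take $\beta_p=1$ and $y=(\log k)^{2-\delta}$ in Theorem \ref{Thm:Main}. The mean of $\lambda_f(p)$ over $p\le y$ is then $O(y^{-\delta}\log y)$, which is less than $(\log k)^{-\delta}$ for large $k$. This gives the first assertion and the upper bound. The forms constructed in \cite[Section 3]{La26} have $\theta_f(p)\le\pi/8$ for all $p\le\log k/(4\log\log k)$, which gives the lower bound.
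\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Littlewood}]
By the zero density estimate of Thorner and Zaman \cite[Theorem 1.2]{ThZa}, the functions $L(s,f)$ with $f\in\F(K)$ have altogether $O(K^{B(1-\sigma)})$ zeros with $\re s>\sigma$ and $|\im s|\le K$, where $B$ is absolute. Hence there is an absolute constant $c_0>0$ such that all but $O(K^{1/2})$ of them are zero-free for $\re s>1-3c_0$ and $|\im s|\le K$.

For these $f$, the convexity bound and the Borel--Carath\'eodory theorem give $\log L(s,f)\ll\log K$ for $\re s\ge1-c_0$ and $|\im s|\le K/2$. Perron's formula with $x=\exp(\sqrt{\log k})$ then shows that
$$
\log L(1,f)=\sum_{p^j\le x}\frac{2\cos(j\theta_f(p))}{jp^j}+o(1).
$$
Put $y=(\log k)^{2-\delta}$, and suppose also that $f$ satisfies the bound of Theorem \ref{Thm:Main} with $\beta_p=1$. By partial summation, the primes in $(y,x]$ contribute $O(y^{-\delta})$. Therefore
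$$
L(1,f)=(1+o(1))\prod_{p\le y}\Big(1-\frac{\lambda_f(p)}p+\frac1{p^2}\Big)^{-1}.
$$
Each factor lies between $(1+1/p)^{-2}$ and $(1-1/p)^{-2}$, and Mertens' theorem completes the proof.
\end{proof}

\section{Proof of Theorem \ref{Thm:Main2}}

It is again enough to work in $\F(K)$. In Section \ref{Sec:Blocks} we take
$$
A=3+\ep,\qquad y=(\log K)^A,\qquad N=K^3.
$$
Then $\alpha>2/3$, and we now put $\kappa=3\alpha/2-1>0$, so that $KN^{-\alpha/2}=K^{-\kappa}$.

Suppose that $p_f>y$, and that $f$ satisfies the bound of Theorem \ref{Thm:Main} with $\beta_p=1$. For $p\in\cP$ we have $0\le\lambda_f(p)\le2$, and hence $\lambda_f(p^2)\le2\lambda_f(p)-1$. It follows that
$$
\sum_{p\in\cP}\lambda_f(p^2)\le4y^{1-\delta}-|\cP|\le-\frac{|\cP|}2.
$$
We apply Lemma \ref{Lem:Majorant} with $\nu=2$, $\beta_p=1$ and $\vartheta=1/2$. The theorem will follow once we show that
\begin{equation}\label{Eq:Goal}
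\Big(\frac{N_I}N\Big)^{\alpha/2}\big|\E\,\Delta(\bn_I^2)\big|\le K^{o(1)}\big(K^{-1/300}+K^{-\kappa/2}\big)
\end{equation}
for every system of blocks and every $I\ne\emptyset$. If $N_I\le K^{9/4}$, then \eqref{Eq:Trivial} bounds the left-hand side by $O(K^{-1/4+1/8}\log K)$. We may therefore assume that $N_I>K^{9/4}$.

Let $w$ be a value of $\bn_I$, so that $w$ is squarefree and $K^{9/4-o(1)}\le w\le K^3$. For $p\mid w$ we have $F(w;p)=-1$, and $F(w;p^j)=0$ for $j\ge2$. By \eqref{Eq:Twisted}, $F(w;c)$ thus vanishes unless $c=ac'$ with $a\mid w$ and $(c',w)=1$. In that case it equals $\mu(a)F(w/a;c')$, where $\mu$ is the M\"obius function. Using \eqref{Eq:Petersson}, \eqref{Eq:Expansion} and Lemma \ref{Lem:Local}, we obtain
\begin{equation}\label{Eq:Decomposition}
\Delta(w^2)=-\pi\im\sum_{q\ge1}\ \sideset{}{^*}\sum_{\chi\bmod q}\Sigma_\chi(w)+O\Big(\frac1K\Big),
\end{equation}
where
$$
\Sigma_\chi(w)=\chi(w)\sum_{a\mid w}\ \sum_{q\mid c_1\mid q^\infty}\ \sum_{(c_2,w)=1}\frac{\mu(a)\overline\chi(ac_2)G(\chi;c_1)g(c_2)}{ac_1c_2}\,V\Big(\frac{4\pi w}{ac_1c_2K^2}\Big).
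$$
All sums converge absolutely, by the decay of $V$ at $0$.

\medskip
\emph{Small conductors.} Let $q\le K^{1/100}$. The values of $g$ in Lemma \ref{Lem:Local} give
$$
\sum_{(c_2,w)=1}\frac{\overline\chi(c_2)g(c_2)}{c_2^{1+s}}=L(1+2s,\overline\chi^2)H(s),
$$
where $\overline\chi^2$ is regarded as a character modulo $q$, and
$$
H(s)=\prod_{p\mid w}\Big(1-\frac{\overline\chi(p)^2}{p^{1+2s}}\Big)\prod_{p\nmid w}\bigg(1+\frac{\overline\chi(p)}{(p-1)p^{1+s}}\Big(1-\frac{\overline\chi(p)^2}{p^{1+2s}}\Big)\bigg).
$$
The function $H$ is holomorphic and $O(d(w))$ for $\re s\ge-1/4$. By Mellin inversion, $\Sigma_\chi(w)$ equals
$$
\frac{\chi(w)}{2\pi i}\int_{(1)}\widetilde V(s)\Big(\frac{4\pi w}{K^2}\Big)^sL(1+2s,\overline\chi^2)H(s)\sum_{a\mid w}\frac{\mu(a)\overline\chi(a)}{a^{1+s}}\sum_{c_1}\frac{G(\chi;c_1)}{c_1^{1+s}}\,ds.
$$
We move the contour to $\re s=-1/4$. The only possible pole is at $s=0$, and it requires $\chi$ to be real. If $q>1$, it is cancelled by \eqref{Eq:Vanishing}. If $q=1$, its residue is real because $\widetilde V(0)$ is real, so it does not contribute to \eqref{Eq:Decomposition}.

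On the new line we use \eqref{Eq:LocalBounds} and the bound $L(1+2s,\overline\chi^2)\ll q(1+|s|)$. The integral is at most $q(w/K^2)^{-1/4}K^{o(1)}\le qK^{-1/16+o(1)}$ in absolute value. Summing over $\chi$, we find that the small conductors contribute $O(K^{-1/40})$ to \eqref{Eq:Decomposition}.

\medskip
\emph{Large conductors.} Now let $q>K^{1/100}$, and put $D=K^{1+\kappa/2}$. Since $w\le K^3$, the terms with $c_1>D$ or $c_2>D$ contribute $O(1/K)$ in total. In the remaining terms $q\le D$. We insert \eqref{Eq:Mellin} and take the expectation over $w=\bn_I$.

The variable $a$ now runs over the squarefree products of primes in $\bigcup_{i\in I}\cP_i$. For fixed $t$, $a$ and $c_2$ we can write
$$
\bn_I^{it}\,\mathbf 1_{a\mid\bn_I}\mathbf 1_{(c_2,\bn_I)=1}=\prod_{i\in I}b_i(\bn_i),
$$
with functions $b_i$ that are bounded by $1$ and do not depend on $\chi$. We have $\sum_a1/a\le\prod_{p\in\cP}(1+1/p)\ll1$ and $\sum_{c_2\le D}g(c_2)/c_2\ll\log K$, and we sum over $c_1$ using \eqref{Eq:LocalBounds}. The contribution of these terms to $|\E\,\Delta(\bn_I^2)|$ is then at most
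\begin{equation}\label{Eq:Large}
K^{o(1)}\max_{K^{1/100}\le Q\le D}\ \sup_{(b_i)}\ \frac1Q\sum_{Q<q\le2Q}\ \sideset{}{^*}\sum_{\chi\bmod q}\ \prod_{i\in I}\big|\E\,b_i(\bn_i)\chi(\bn_i)\big|.
\end{equation}

Given $Q$, choose disjoint subsets $I_1,I_2\subseteq I$ of equal size, as large as possible subject to $X:=N_{I_1}\le Q^2$. Then $X\ge\min(Q^2,N_I^{1/2})/y^2$. For $j=1,2$, the product of the expectations over $i\in I_j$ is a character sum of length at most $X$. By \eqref{Eq:Atoms}, the sum of the squares of the absolute values of its coefficients is at most $X^{-\alpha}K^{o(1)}$. The large sieve for primitive characters \cite[Theorem 7.13]{IwKo} therefore gives
$$
\sum_{q\le2Q}\ \sideset{}{^*}\sum_{\chi\bmod q}\ \prod_{i\in I_j}\big|\E\,b_i(\bn_i)\chi(\bn_i)\big|^2\le Q^2X^{-\alpha}K^{o(1)}.
$$
We bound the factors with $i\notin I_1\cup I_2$ by $1$ and apply the Cauchy--Schwarz inequality. Since $\alpha>2/3$, the quantity \eqref{Eq:Large} is at most
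$$
K^{o(1)}\max_{K^{1/100}\le Q\le D}\big(Q^{1-2\alpha}+QN_I^{-\alpha/2}\big)\le K^{o(1)}\big(K^{-1/300}+DN_I^{-\alpha/2}\big).
$$
We multiply by $(N_I/N)^{\alpha/2}\le1$ and note that $DN^{-\alpha/2}=K^{-\kappa/2}$. This proves \eqref{Eq:Goal}, and with it the theorem. \qed

\end{document}
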